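# The Continuum Limit of Evaporation Dynamics for Steps and Grooves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the equation of motion of a gently corrugated crystal facet from the zero-temperature hypercube stacking model with next-nearest-neighbor interactions. A profile of height $N$ and width $L\gg N$ evolves on the time scale $L^4/N^2$ and converges to the solution of $h_t=\pi^2h_x^2h_{xx}$. The proof covers steps of both signs, including their annihilation, and the slope $N/L$ may vanish arbitrarily slowly. A train of $N$ steps spreads into a semicircle of radius $2\sqrt N(pt)^{1/4}$, where $p$ is the attempt rate. Periodic grooves follow the equation of Lançon and Villain. For small slopes this confirms a conjecture of Tang and rules out the alternative profile proposed by Hager.

## I. Introduction

Below the roughening transition a surface flattens by the motion of steps. For evaporation dynamics, Lançon and Villain [2] and Spohn [3] combined entropic step repulsion with a mobility proportional to the step density. They obtained

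$$h_t=D\,h_x^2\,h_{xx}. \tag{1}$$

Hager [1] tested (1) by simulating the hypercube stacking model at zero temperature. Step trains followed the Barenblatt solution, with fitted constants. For grooves he found an apparent decay time $L^{2.15}$ instead of $L^2$. He also argued that the annihilation of the top steps gives the tips a nonzero mobility, so that a free boundary problem replaces (1) even as $L\to\infty$. Tang [4] conjectured that (1) becomes exact. The controversy about the tips is reviewed in [5]. The porous medium equation, which the slope in (1) obeys, has recently been discussed for interacting directed strings [6].

Rigorous continuum limits are known for continuous heights [7] and for lozenge tilings with nonlocal tower moves [8]. For tilings with single-atom moves, the strongest results we know determine the mixing time up to a factor $L^{o(1)}$ [9,10], without giving an equation of motion. The equilibrium fluctuations of two reflecting lines are treated in [11]. In these lattice models steps never annihilate.

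We prove that (1) is the small-slope limit of Hager's model, and that $D=\pi^2p$. Section II defines the model and states the theorem. Sections III and IV apply it to step trains and grooves, and Section V concludes. Appendices A–C contain the proof.

## II. The hypercube stacking model and its limit

A crystal is a set of occupied sites $(j_1,j_2,j_3)\in\mathbb Z^3$ that is closed under lowering any coordinate. This is the solid-on-solid (SOS) condition. We use the coordinates

$$x=j_1-j_2,\qquad y=j_3,\qquad k=j_1+j_2+j_3,$$

so $x+y+k$ is even. An atom $(x,y,k)$ rests on $(x\pm1,y,k-1)$ and $(x,y-1,k-1)$. Its six neighbors within layer $k$ are at $(x\pm2,y)$ and $(x\pm1,y\pm1)$. The height $H(x,y)$ is the largest occupied $k$.

We take the zero-temperature rates of [1], in continuous time. Every site has two independent Poisson clocks of rate $p$.

- The first fills the site if at least three of its six neighbors are occupied.
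- The second empties it if at most three are occupied.

Moves that violate the SOS condition are rejected. Crystals driven by the same clocks stay ordered by inclusion, and a flat surface is frozen. The rules are invariant under $x\to-x$, and under inversion combined with the exchange of atoms and vacancies.

Suppose that layer $k$ occupies $x\le X_k(y)$, where $|X_k(y+1)-X_k(y)|=1$. These are the (11) steps of [1], and the SOS condition reads $X_{k-1}\ge X_k+1$. Counting neighbors shows that the only moves are *corner flips*. A local minimum of $X_k$ advances by 2, or a local maximum recedes by 2, at rate $p$ unless another step blocks it.

Let the surface have an even period $M\le\infty$ in $y$. In $x$ it may be infinite or have an even period of at least $L$. We consider any sequence with

$$L\to\infty,\qquad \frac NL\to0,\qquad \frac{N}{(\log L)^j}\to\infty\ \text{ for all } j,\qquad M\ge L^2N^{-8/7}, \tag{2}$$

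and set $T=L^4/(pN^2)$. The $L\times L$ lattice is included when $N\ge L^{7/8}$.

For bounded, uniformly continuous $h_0$, let $h$ be the bounded continuous viscosity solution of

$$h_t=\pi^2h_x^2h_{xx},\qquad h(\cdot,0)=h_0. \tag{3}$$

It exists, and it lies above every bounded upper semicontinuous subsolution that starts below $h_0$ [12]. Viscosity solutions coincide with continuous weak solutions of $h_t=\frac{\pi^2}3(h_x^3)_x$ [13].

**Theorem.** *Assume (2). Let the initial crystals satisfy $|H|=O(N)$ and $H(x,y,0)\le Nh_0(x/L)+o(N)$ uniformly. Then for all $R,\delta>0$, with probability tending to one,*

$$H(x,y,t)\le N\,h(x/L,t/T)+\delta N\qquad\text{for all } |x|\le RL,\ |y|\le L^9,\ t\le RT .$$

*The corresponding statement holds for lower bounds. In particular, $H/N\to h$ if $H/N\to h_0$ uniformly at time zero.*

The initial crystal need not be in local equilibrium, and it may contain islands and holes.

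## III. Step geometry

### A. Continuum theory

Substituting $h=\Phi(s)$ with $s=xt^{-1/4}$ in (3) gives $\pi^2\Phi'\Phi''=-s/4$ wherever $\Phi'\neq0$. The solution with a unit drop is

$$h^B(x,t)=\frac1{2\pi}\int_{xt^{-1/4}}^\infty\sqrt{(4-s^2)_+}\;ds. \tag{4}$$

Since $(h^B_x)^3$ is continuously differentiable, this is a weak solution.

### B. Lattice result

**Corollary 1.** *Let $N$ steps of equal sign separate two flat terraces, and put $L=\sqrt N(pt)^{1/4}$. Suppose that $pt/N^2\to\infty$, that $N$ exceeds every power of $\log t$, and that $M\ge N^{-1/7}\sqrt{pt}$. If the steps start within $o(L)$ of $x=0$, then for each $y$, weakly in probability,*

$$\frac1N\sum_{k=1}^N\delta_{X_k(y,t)/L}\ \longrightarrow\ \frac1{2\pi}\sqrt{(4-s^2)_+}\,ds .$$

*Proof.* Here $T=t$ and (2) holds. For every $\tau>0$, the rescaled initial surface lies between $h^B(x\pm3\tau^{1/4},\tau)$, up to $o(1)$. Apply both halves of the theorem and let $\tau\to0$. ∎

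Any fixed initial spacing of the steps is allowed. The two fit parameters of Eq. (7) of [1], the Barenblatt slope $c_0t^{-1/4}(a^2-x^2t^{-1/2})_+^{1/2}$, are therefore

$$c_0=\frac1{2\pi\sqrt p},\qquad a^2=4N\sqrt p .$$

The fits reported there obey $a^2\propto N$ and $c_0a^2=2N/\pi$. We have not converted the units of that sublattice algorithm to ours, so we claim no numerical test of the prefactor.

## IV. Periodic grooves

### A. Continuum theory

Take $h_0=\sin2\pi x$. Equation (3) has the separable solution $t^{-1/2}W(x)$ of [2,3], where $W$ is odd, has period 1 and is positive on $(0,\frac12)$. Integrating $-W/2=\pi^2W'^2W''$ and fixing the quarter period gives

$$\pi^2W'^4=W_0^2-W^2,\qquad W_0=\frac1{16\pi I^2}\approx0.0139,\qquad I=\int_0^1\frac{ds}{(1-s^2)^{1/4}}\approx1.198 .$$

Near a tip, $W_0-W\propto|\delta x|^{4/3}$.

By symmetry $h$ vanishes at $0$ and $\frac12$. Between these points, $\sin2\pi x$ lies between two positive multiples of $W$. Comparison gives constants $t',t''>0$ such that

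$$(t+t')^{-1/2}\,W\le h\le(t+t'')^{-1/2}\,W\qquad\text{on }[0,\tfrac12]. \tag{5}$$

### B. Lattice result and discussion

Because (2) sets no rate for $N/L\to0$, the theorem also gives information at fixed slope, which is the setting of [1].

**Corollary 2.** *On the $L\times L$ lattice let $N=\varepsilon L$ and $H(x,y,0)=N\sin(2\pi x/L)+O(1)$. For all $R,\delta>0$ there is an $\varepsilon_0>0$ such that, for each fixed $\varepsilon<\varepsilon_0$ and all large $L$,*

$$\mathbb P\Big(\sup_{x,\,y,\ t\le RT}|H/N-h(x/L,t/T)|>\delta\Big)\le\delta,\qquad T=\frac{L^2}{p\,\varepsilon^2}.$$

*Proof.* Otherwise there are counterexamples with $\varepsilon\to0$ and with $L$ so large that (2) holds. This contradicts the theorem. ∎

This settles two questions of [1] for small slopes.

*Wavelength dependence.* With probability close to one, the time needed to halve the amplitude lies between two absolute multiples of $L^2/(p\varepsilon^2)$. Neither an exponent $2.15$ nor a logarithmic factor survives as $L\to\infty$.

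*Shape.* By (5), for large $t/T$ the limiting profile approaches $L^2(pt)^{-1/2}W(x/L)$. The profile proposed in [1] for $L\to\infty$ has slope proportional to $[1-(4x/L)^2]^{1/2}$ and tip exponent $3/2$. Its amplitude divided by $L/4$ times its maximal slope is $\pi/4\approx0.785$, whereas for $W$ this ratio is $1/I\approx0.835$. The proposed profile is therefore not the limit.

## V. Conclusion

Equation (1) with $D=\pi^2p$ is exact for the zero-temperature model in the limit of many steps and small slope. Step annihilation contributes neither a tip mobility nor a facet to this limit.

The threshold $\varepsilon_0$ is not explicit, and we do not determine the corrections at fixed slope. Profiles with few steps, for which Tang's logarithmic corrections may matter, and positive temperatures remain outside the theorem.

## Appendix A: Steps on a ring in equilibrium

We compare the surface locally with a weakly driven system of steps on a ring. Comparison on mesoscopic boxes was used for mixing times in [9,10]. Here we need the exact velocity of the comparison surface.

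Set $p=1$ and $A=(\log L)^2$. Let $\ell\le L$ be a multiple of 4 and let $n$ be odd. Assume that $r=n/\ell\to0$ and that $n$ exceeds every power of $A$. For a fixed $K\ge2$ put

$$\vartheta=2\pi/\ell,\qquad m=\lceil K\ell/r\rceil,\qquad t_1=(\ell/r)^2,\qquad\lambda=rA/\ell^2 .$$

An event is *negligible* if its probability is eventually below $e^{-jA^2}$ for every $j$. It holds *with overwhelming probability* (w.o.p.) if its failure probability is eventually below $L^{-j}$ for every $j$. Constants $c,C$ do not depend on $K$ or on the tolerance $\gamma\in(0,1)$ used below. The symbols $O$ and $o$ may depend on all fixed parameters.

A configuration consists of paths $Z_i(y)\equiv y \pmod 2$, for $0\le y\le m$, with increments $\pm1$ and

$$Z_{i+1}\ge Z_i+2,\qquad Z_{i+n}=Z_i+\ell .$$

It describes the crystal steps $X_{-i}=Z_i-i$. Define the periodic height $\eta(z,y)=rz-\min\{i:Z_i(y)\ge z\}$. With $\psi(\theta)=\{\theta/2\pi\}-\frac12$, where braces denote the fractional part, summing over one period gives

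$$\eta(z,y)=s(y)-\sum_{i=1}^n\psi\big(\vartheta Z_i(y)-\vartheta z\big),\qquad s(y)=\frac1\ell\sum_{i=1}^nZ_i(y)-\frac n2-1. \tag{A1}$$

Thus $s(y)$ is the mean height of row $y$. Relabeling the paths changes $\eta$ by an integer.

### 1. A solvable curved state

Fix $\alpha\in\mathbb R$ and put

$$a=-2\pi\alpha A,\qquad b=\frac{a\sin(\vartheta/2)}{\cos\pi r},\qquad \nu=\frac{n-1}2,\qquad p_\pm(z)=1\mp b\sin\big(\vartheta(z\mp\nu)\big).$$

The operator $\chi\mapsto p_+(z)\chi(z+1)+p_-(z)\chi(z-1)$ preserves the span of $e^{ik\vartheta z}$, $|k|\le\nu$, because the terms of frequency $\pm(\nu+1)$ cancel. The determinant of these $n$ functions is proportional to $\Psi(Z)=\prod_{i<j}\sin\frac\vartheta2(Z_j-Z_i)$, which vanishes when two paths meet. Hence, for a constant $\Lambda$,

$$P(Z\to Z+e)=\frac{\Psi(Z+e)}{\Lambda\Psi(Z)}\prod_ip_{e_i}(Z_i),\qquad e\in\{\pm1\}^n,$$

is a Markov kernel on rows. It is reversible for $\Psi^2\prod_iw(Z_i)$, where $w(z+1)/w(z)=p_+(z)/p_-(z+1)$. This ratio is inverted by $z\to-1-z$, so $w$ is periodic.

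Let $\pi_\alpha$ be the law of this chain in equilibrium, labeled so that $0\le s(0)<1$. It is a lattice analog of the Gross–Witten–Wadia ground state of trapped fermions [14].

Put $G(z)=p_+(z-\frac12)p_-(z+\frac12)$. Then

$$G(z)=1+2b\sin(\pi r)\cos\vartheta z-b^2\sin(\vartheta z-\pi r)\sin(\vartheta z+\pi r). \tag{A2}$$

By the choice of $b$, the increments of $\log w(z)-a\cos\vartheta z$ are $O(b^2)$. This function therefore has total variation $O(A^2/\ell)$ around the ring.

**Lemma 1.** *The density $d\pi_\alpha/d\pi_0$ has $L^2(\pi_0)$ norm $e^{O(A^2)}$. Moreover, let $d=\lceil n/(\gamma A)\rceil$, and for points $z_1,\dots,z_J$ put*

$$V=1+\sum_{k=1}^d\frac1k\Big|\frac1J\sum_je^{ik\vartheta z_j}\Big|^2 .$$

*Then for large $L$ and every row,*

$$\pi_\alpha\Big(\Big|\frac1J\sum_j\big[\eta(z_j,y)-s(y)-\alpha A\sin\vartheta z_j\big]\Big|>\gamma A\Big)\le Ce^{-c\gamma^2A^2/V}. \tag{A3}$$

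*Proof.* Let $\varphi$ be a real trigonometric polynomial of degree at most $d$, with coefficients $\varphi_k$ and $\|\varphi\|_\infty=O(A)$. Under $\pi_0$, the mean of $\exp\sum_i\varphi(\vartheta Z_i)$ is the $n\times n$ Toeplitz determinant of $e^\varphi$, with Fourier integrals replaced by sums over $\ell/2$ points.

Shifting the contour by $1/d$ bounds the $k$th coefficient of $e^\varphi$ by $e^{O(A)-|k|/d}$. Since $(\ell/2-n)/d\gg A$, the replacement changes the entries by less than $e^{-jA}$ for every $j$. The Toeplitz matrix is at least $e^{-O(A)}$, so its determinant changes by a factor $1+o(1)$.

We use two classical facts.

- The Toeplitz determinant is at most $\exp(n\varphi_0+\sum_{k\ge1}k|\varphi_k|^2)$. This is the monotone form of the strong Szegő theorem [15].
- For $\varphi=a\cos\theta$ it equals $e^{a^2/4}$ times the probability that a random permutation of Poisson$(a^2/4)$ size has no increasing subsequence longer than $n$ [16]. This probability tends to one, because $n\gg a^2$.

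In the row ensemble $\Psi^2\prod_ie^{a\cos\vartheta Z_i}$ we thus have

$$\mathbb E\,e^{\sum_i\varphi(\vartheta Z_i)}\le2\exp\Big(n\varphi_0+a\operatorname{Re}\varphi_1+\sum_{k\ge1}k|\varphi_k|^2\Big). \tag{A4}$$

Vaaler [17] gives uniformly bounded polynomials $\psi^-\le\psi\le\psi^+$ of degree $d$ with

$$\psi_0^\pm=\pm\frac1{2d+2},\qquad|\psi_k^\pm|\le\frac C{|k|},\qquad\psi_1^\pm=\psi_1+O(1/d).$$

Insert $\varphi=\pm\frac\mu J\sum_j\psi^\pm(\cdot-\vartheta z_j)$, with $0<\mu\le A$, in (A4). The exponent is at most

$$\mu\Big(\frac{\gamma A}2\mp\frac{\alpha A}J\sum_j\sin\vartheta z_j+o(1)\Big)+C\mu^2V .$$

By (A1), the choice $\mu=c\gamma A/V$ proves (A3) for this ensemble. The choice $a=0$, $J=1$, $\mu=A$ shows that

$$\max_{z,y}|\eta-s|>A^2\quad\text{is negligible under }\pi_0. \tag{A5}$$

The density $d\pi_\alpha/d\pi_0$ is proportional to the product of $\sqrt w$ over path ends and of $\sqrt G$ over the midpoints of all increments. By (A2) and $nmb^2=O(A^2)$, its logarithm is

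$$\text{const}+\sum_yc_y\sum_i\cos\vartheta Z_i(y)+O(A^2),\qquad\sum_y|c_y|=O(A).$$

Hölder's inequality over the rows and (A4) with $a=0$ bound the exponential moments of the sum. Jensen's inequality bounds the normalization from below. This proves the $L^2$ estimate.

The event in (A5) is therefore negligible under both tilted ensembles. Outside it, summation by parts shows that replacing $e^{a\cos\vartheta z}$ by $w$ changes the log density of a row by a constant plus $O(A^4/\ell)=o(1)$. Hence (A3) holds for $\pi_\alpha$. ∎

**Lemma 2.** *The event $F=\{\max_{z,y}|\eta-\alpha A\sin\vartheta z|\le\gamma A\}$ satisfies $\pi_\alpha(F)\to1$.*

*Proof.* By (A3) with $J=1$ and a union bound, it suffices to show that $\max|s|/A\to0$ in probability. Let $\xi_y=\ell\,[s(y+1)-s(y)]$. Given row $y$, under $\pi_0$,

$$\mathbb E\,e^{\mu\xi_y}=\prod_{|k|\le\nu}\frac{\cosh(\mu+ik\vartheta)}{\cos k\vartheta}\le e^{Cn\mu^2}.$$

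The transition probabilities of $\pi_\alpha$ exceed those of $\pi_0$ by at most a factor $e^{Cn|b|}\le e^A$. Hence $\mathbb E_\alpha\xi_y^2\le CnA$.

Let $\bar\xi_y$ be the mean of $\xi_y$ given row $y$, so $|\bar\xi_y|\le n$. Following Lyons and Zheng [18], write

$$2\xi_y=(\xi_y-\bar\xi_y)+(\xi_y+\bar\xi_{y+1})+(\bar\xi_y-\bar\xi_{y+1}).$$

By reversibility, these are a forward martingale increment, a backward martingale increment and a telescoping term. Doob's inequality gives $\mathbb E\max s^2\le C(1+mnA/\ell^2)=O(A)$. ∎

### 2. Blocked corners

An allowed flip $e$ moves one path from $z_e-\sigma_e$ to $z_e+\sigma_e$, where $\sigma_e=\pm1$. In its row, let $j_-$ count the consecutive sites $z_e-3,z_e-5,\dots$ that carry local minima. Let $j_+$ count the consecutive sites $z_e+3,z_e+5,\dots$ that carry local maxima. Put

$$\omega_e=(1+j_-)(1+j_+)-1 .$$

A flip and its reverse have the same $\omega_e$. With $\Delta$ the discrete Laplacian in $y$, and sums over the allowed flips in one period of row $y$,

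$$\sum_e\sigma_e=\frac\ell2\,\Delta s(y)-\sum_e\sigma_e\omega_e. \tag{A6}$$

To see this, take an empty site with $i$ consecutive minima directly below it and $j$ consecutive maxima directly above it. It contributes $i(j+1)-(i+1)j=i-j$ to $\sum\sigma_e(1+\omega_e)$, and every corner is counted at exactly one empty site. This is the identity behind the tower moves of [19].

**Lemma 3.** *There is a sequence $\delta_L\to0$ such that, outside a $\pi_0$-negligible event, every row $0<y<m$ satisfies*

$$\Big|\sum_e1-\frac n2\Big|+\Big|\sum_e\sin\vartheta z_e\Big|+\sum_e\omega_e^2\le\delta_Ln. \tag{A7}$$

*Proof.* Split the row into maximal clusters whose successive gaps are at most 4. Let $Y$ be the sum of $q^4$ over the clusters of size $q\ge2$. Then $\sum\omega_e^2\le2Y$, and at most $Y$ corners are blocked.

The row is determinantal with a Hermitian projection kernel of diagonal $2r$. By Hadamard's inequality, any $q$ given sites are occupied with probability at most $(2r)^q$. There are at most $\ell2^q$ possible clusters of size $q$. A cluster larger than $n^{1/8}$ is therefore negligible. Expanding the product over the smaller clusters gives

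$$\mathbb E\prod e^{q^4/\sqrt n}\le\exp\Big(\ell\sum_{q\ge2}\frac{2q^4}{\sqrt n}(4r)^q\Big)\le e^{Cr\sqrt n}.$$

So $Y>Crn+n^{3/4}$ is negligible.

It remains to count all corners, blocked or not. The weight of rows $y-1,y,y+1$ is proportional to $\Lambda^{-2}\Psi(Z(y-1))\Psi(Z(y+1))$, and $\Lambda=\prod_k2\cos k\vartheta\ge2^ne^{-Cr^2n}$. Use $2\Psi\Psi'\le\Psi^2+\Psi'^2$. The law of the three rows is then at most $e^{Cr^2n}$ times a mixture of laws in which one outer row is given and all increments are independent.

Under those laws the corner indicators are independent fair coins. Also $\sum_i\sin\vartheta Z_i=O(A^2)$ by (A5). Since $r\to0$, Hoeffding's inequality completes the proof. ∎

## Appendix B: The driven ring

Fix a smooth function $B$ with compact support in $(0,1)$. Freeze rows $0$ and $m$. Give each allowed flip the rate $e^{\sigma_ef(z_e,y)}$, where

$$f=g+\beta,\qquad g(z)=\frac12\log\frac{G(z+\frac12)}{G(z-\frac12)},\qquad\beta(y)=\lambda B(y/m).$$

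For $\beta=0$ the measure $\pi_\alpha$ is reversible. By (A2),

$$g=\lambda\,[\,4\pi^4\alpha\sin\vartheta z+o(1)\,]. \tag{B1}$$

The process is monotone both in its initial state and in the force $f$. Put

$$U(z,y,t)=\alpha\sin\vartheta z+\frac t{t_1}B(y/m).$$

**Proposition.** *Given $\alpha$, $B$ and $\gamma$, let $K$ be sufficiently large. Started from any configuration in $F$, the process satisfies w.o.p.*

$$|\eta-AU|\le12\gamma A\qquad\text{for all } z,\ y\text{ and }t\le t_1 .$$

*Proof.* We use two standard estimates.

- A martingale with jumps at most $j$ and predictable quadratic variation at most $v$ exceeds $x$ in modulus with probability at most $2e^{-x^2/[2(v+jx)]}$ (Bernstein's inequality).
- If the force is changed by at most $\rho\lambda$, Girsanov's formula gives a density on $[0,t_1]$ with second moment at most

$$\exp(C\rho^2\lambda^2nmt_1)\le\exp(C\rho^2KA^2). \tag{B2}$$

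In Steps 1–3 the driven process starts from $\pi_\alpha$. By Lemma 1 and (B2), an event that is negligible for the undriven process started from $\pi_0$ is also negligible for the driven one. The undriven process is stationary and has total rate at most $nm$. We may therefore assume (A7) at all times up to $t_1$.

*Step 1: blocking has no net effect.* Let $\chi(y,t)$ be deterministic, with $|\chi|=O(1/\ell)$ and $n\int_0^{t_1}\sum_y\chi^2\,dt=O(1)$. For fixed $t\le t_1$ and any fixed $\delta>0$, we claim that

$$|\mathcal I|>\delta A\ \text{ is negligible},\qquad \mathcal I=\int_0^t\sum_{y,e}\chi\,\sigma_e\omega_e\,dt'. \tag{B3}$$

It suffices to treat the undriven process. Let $\mathcal J$ be the sum of $\chi\sigma_e\omega_e$ over the flips that occur. It changes sign under time reversal, so $\mathcal J-\mathcal I$ and $-\mathcal J-\mathcal I$ are terminal values of a forward and a backward martingale. Stopped when (A7) fails, both have quadratic variation $O(\delta_L)$ and jumps $O(\sqrt n/\ell)=o(1/A)$. Bernstein's inequality gives (B3).

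*Step 2: the row means.* By (A6), (A7) and (B1),

$$ds=\Big[\Delta s+\frac A{t_1}\big(B(y/m)+o(1)\big)-\frac2\ell\sum_e\sigma_e\omega_e\Big]dt+d\mathcal M_y .$$

The martingales $\mathcal M_y$ are orthogonal. They have jumps $2/\ell$ and quadratic variation at most $Cn/\ell^2$ per unit time.

Solve this equation with the Dirichlet heat kernel $P_t$, which satisfies

$$\frac n{\ell^2}\int_0^{t_1}\sum_{y'}P_t(y,y')^2\,dt\le\frac{Cn\sqrt{t_1}}{\ell^2}=C .$$

If the initial state lies in $F$, the initial and boundary values contribute at most $\gamma A$. The source contributes $A(t/t_1)B$, with error at most $CA/K^2+o(A)$. The blocking term is controlled by (B3) with $\chi=2P_{t-t'}/\ell$, and the martingale by Bernstein's inequality. So for large $K$, outside an event of probability $e^{-c\gamma^2A^2}$, a start in $F$ implies

$$|s(y,t)-A(t/t_1)B(y/m)|\le2\gamma A\qquad\text{for all } y,\ t\le t_1. \tag{B4}$$

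Here we took a union bound over rows and integer times. More than $\ell$ flips in one row in unit time is negligible, which covers the remaining times.

*Step 3: the shape within a row.* Let $Q^\pm=\sum_{y,e}e^{\sigma_e(g\pm\beta)}$. By detailed balance for $g$, the driven probability flow into a state $Z$ under $\pi_\alpha$ is $\pi_\alpha(Z)Q^-(Z)$. The outflow is $\pi_\alpha(Z)Q^+(Z)$. The Feynman–Kac formula then gives, for every set $S$,

$$\mathbb E\Big[\mathbf 1_S(Z_t)\exp\int_0^t(Q^+-Q^-)\,dt'\Big]=\pi_\alpha(S). \tag{B5}$$

By (A6) and summation by parts,

$$Q^+-Q^-=\ell\sum_ys\,\Delta\sinh\beta-2\sum_{y,e}\sigma_e\omega_e\sinh\beta+2\sum_{y,e}\beta g+O(nm\lambda^3).$$

Under (B4), the first term integrates to at most $CA\ell\lambda t_1/m\le CA^2/K$ in modulus. The second integrates to at most $A^2/K$, by (B3) with $\chi=2A^{-1}\sinh\beta$. The last two give $o(A^2)$ by (A7) and (B1). Thus, apart from the exceptional events, a start in $F$ followed by $Z_t\in S$ has probability at most $e^{CA^2/K}\pi_\alpha(S)$.

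Put $J=\lceil\log L\rceil$. There are even integers $d_1,\dots,d_J\in[0,\ell/K]$ for which $V\le C\log K$. Indeed, for independent uniform choices and $k\le d$,

$$\mathbb E\Big|\frac1J\sum_je^{ik\vartheta d_j}\Big|^2\le\frac1J+\min\Big(1,\frac{CK^2}{k^2}\Big).$$

Take $K$ so large that $1/K\ll\gamma^2/\log K$. Combining (A3), (B4) and (B5), we obtain for fixed $z,y,t$

$$\mathbb P\Big(Z_0\in F,\ \Big|\frac1J\sum_j\eta(z+d_j,y,t)-AU(z,y,t)\Big|>4\gamma A\Big)\le e^{-c\gamma^2A^2/\log K}. \tag{B6}$$

*Step 4: from averages to points.* Now start $\eta$ from a fixed $\zeta\in F$. Let $\eta'$ start from $\zeta$ raised by $\lceil3\gamma A\rceil$, with force $f+C_1\lambda/K$. For a suitable constant $C_1$ and large $K$, the process $\eta'$ dominates the translate of $\eta$ by any $d_j$. Here the translate is relabeled so that its height is $\eta(\cdot-d_j)$ plus a number in $[0,1)$.

By Harris's theorem [20], a finite monotone Markov process that jumps only between comparable states, started from a fixed state, has positively correlated increasing events at each time. With $v=A[U(z,y,t)+11\gamma]$ this gives

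$$\mathbb P\big(\eta(z,y,t)\ge v\big)^J\le\prod_j\mathbb P\big(\eta'(z+d_j,y,t)\ge v\big)\le\mathbb P\Big(\frac1J\sum_j\eta'(z+d_j,y,t)\ge v\Big).$$

In turn, $\eta'$ is dominated by the process with the same force, started from $\pi_\alpha(\cdot\,|F)$ raised by $\lfloor6\gamma A\rfloor$. Remove the extra force by (B2) and the Cauchy–Schwarz inequality. By Lemma 2 and (B6), the right side is at most

$$2\exp\Big(\frac{CA^2}K-\frac{c\gamma^2A^2}{2\log K}\Big).$$

For large $K$ the exponent is a negative multiple of $A^2$. Since $A^2/J\sim(\log L)^3$, we get $\eta(z,y,t)<v$ w.o.p. The lower bound follows in the same way, with lowered initial states and force.

Finally take a union bound over integer $z,y,t$. The height at a point makes unit jumps at a bounded rate, so w.o.p. it changes by at most $A^{3/4}$ in unit time. ∎

## Appendix C: Proof of the theorem

Let $\ell$ be the multiple of 4 nearest to $L\sqrt{A/N}$, and extend the clocks to negative times.

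A *barrier* on a space-time box is a moving crystal $\hat H$ with two properties inside the box. It performs every condensation that the clocks and the rules prescribe for it, and possibly more. It performs no evaporations except prescribed ones.

Call a site *bad* if it is occupied in $H$ and empty in $\hat H$. A site can become bad only when one of its clocks rings while one of the twelve sites entering its rules is bad. So if $H\le\hat H$ holds at one time, and afterwards near the sides of the box, it persists throughout the box.

Fix a site $(x_*,y_*,k_*)$ and a time $t_*$. Write $\xi=(x-x_*)/\ell$ and $\tau=(t-t_*)/t_1$.

### 1. A barrier on a slope

**Lemma 4.** *Let $v>\pi^2\kappa$. There are constants $\mu,\xi_0,\tau_0,K>0$ with the following property. Let $n$ be odd with $N^{1/6}/2\le n=O(\sqrt{NA})$, and put*

$$\Phi=k_*\pm\frac{n}{\ell-n}(x-x_*)+A\Big(\frac{\kappa\xi^2}2+v\tau\Big).$$

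*Then w.o.p. there is a barrier on the box $|\xi|\le\xi_0$, $|y-y_*|\le m/4$, $-\tau_0\le\tau\le0$ such that*

- *$\hat H\ge\Phi+\mu A/4$ at the initial time and near the sides;*
- *$\hat H(x_*,y_*,t_*)<k_*$;*
- *$\hat H=k_*+o(N)$ throughout.*

*Proof.* By reflection we may take the minus sign. Choose $\kappa'>\kappa$ and $v'$ with $\pi^2\kappa'<v'<v$, and set $\alpha=-\kappa'/(4\pi^2)$. Choose $B\ge v'$ on $[\frac15,\frac45]$, with $B(\frac12)=v'$ and with $B\ge v$ near $\frac14$ and $\frac34$. Take $\xi_0<\frac18$ so small that, for $|\xi|\le2\xi_0$,

$$v'>\pi^2\kappa'\cos2\pi\xi,\qquad\alpha(\cos2\pi\xi-1)\ge\frac{\kappa\xi^2}2+\frac{(\kappa'-\kappa)\xi^2}4 .$$

Then take $\tau_0\le1$ so small that $\mu=(v-v')\tau_0\le(\kappa'-\kappa)\xi_0^2/4$.

Start the driven ring at $\tau=-\tau_0$ and regard it as a crystal. Since $rX_{-i}=(1-r)i+\eta(Z_i)$, this crystal has mean slope $-n/(\ell-n)$. By the Proposition, its deviation from that plane is $AU$ up to $13\gamma A$.

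Place the point $z=\ell/4$, $y=\lfloor m/2\rfloor$ at $(x_*,y_*)$. Take $\gamma$ small and adjust the height so that, with error at most $\mu/8$,

$$\frac{\hat H-\Phi}A=\alpha(\cos2\pi\xi-1)-\frac{\kappa\xi^2}2+(\tau+\tau_0)(B-v)+\frac\mu2 .$$

The three listed properties follow.

By (B1), the force on the flips in the box is $\lambda[B-\pi^2\kappa'\cos2\pi\xi+o(1)]>0$. Their rates can therefore be realized by adding to the crystal's condensation clocks and thinning its evaporation clocks. The box contains at most one periodic image of each flip, and it fits in the crystal because $m=O(AL^2N^{-7/6})=o(M)$. All other flips use independent clocks. ∎

### 2. A barrier in a valley

**Lemma 5.** *Let $q=\lceil N^{1/6}\rceil$ and $t_2=jqT/N$, with $j$ a fixed positive integer. Consider the box $|\xi|\le1$, $|y-y_*|\le L^5$, $t_*-t_2\le t\le t_*$. The following holds w.o.p. If $H\le k_*-2q$ across the box at some time, and $H\le k_*+2q$ in the box afterwards, then $H(x_*,y_*,t_*)<k_*$.*

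*Proof.* Put $d=At_2^{1/4}$. At time $t_*-t_2$, fill all layers up to $k_*-q$. For $1\le i\le4q$, fill layer $k_*-q+i$ outside two straight steps at $x_*\pm3id+O(1)$. This valley has width $O(qd)=O(ALN^{-13/24})=o(\ell)$.

Let each step make corner flips with the crystal's clocks, ignoring the other steps. It obeys $dX=\Delta X\,dt+d\mathcal M$. In Duhamel's formula the martingale has jumps at most 2 and quadratic variation $O(\sqrt{t_2}+t_2/M)=O(\sqrt{t_2})$. By Bernstein's inequality, w.o.p. no step moves by more than $d$ anywhere in the box. The steps then never meet there, and so they form a barrier.

Under the hypotheses, bad sites can enter only through the sides $|y-y_*|=L^5$. To reach $(x_*,y_*,k_*)$ they need a time-ordered chain of at least $L^5/2$ clock rings at neighboring sites. The expected number of such chains of length $i$ is at most $(Ct_2)^i/i!$. Since $t_2\le L^4$, w.o.p. there is none. ∎

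### 3. Passage to the limit

We use the method of half-relaxed limits [21]. It suffices to prove almost sure convergence along subsequences with $\sum1/L<\infty$.

By the Borel–Cantelli lemma, Lemmas 4 and 5 then hold for all large $L$, for each rational $\kappa,v$ and each $j$. They hold simultaneously for all admissible $n$ and for all sites and integer times of size at most $L^{11}$. Likewise, no height in this range changes by more than $A^{3/4}$ in unit time.

Since flat surfaces are frozen, $|H|=O(N)$ at all times. Define the bounded upper semicontinuous function

$$\bar h(\bar x,\bar t)=\limsup_{L\to\infty,\ (x/L,\,t/T)\to(\bar x,\bar t)}\ \sup_y\Big[\frac{H(x,y,t)}N-\frac{|y|}{L^{10}}\Big].$$

**Claim.** *Let $\varphi$ be smooth and let $\bar h-\varphi$ have a local maximum at $(\bar x,\bar t)$. If $\bar t>0$, or if $\bar t=0$ and $\bar h(\bar x,0)>h_0(\bar x)$, then $\varphi_t\le\pi^2\varphi_x^2\varphi_{xx}$ at that point.*

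Suppose not. We may take the maximum to be strict. Along a subsequence, there are points $(x_*,y_*,t_*)$ with integer $t_*$ and $(x_*/L,t_*/T)\to(\bar x,\bar t)$ that maximize

$$H/N-|y|L^{-10}-\varphi(x/L,t/T)$$

over a fixed macroscopic neighborhood, up to $o(A/N)$. Put $k_*=H(x_*,y_*,t_*)$ and $u=\frac NL\varphi_x(x_*/L,t_*/T)$. Then $|y_*|=O(L^{10})$ and $\liminf k_*/N\ge\bar h(\bar x,\bar t)$.

For $|\xi|\le1$, $|y-y_*|\le L^5$, $t\ge0$ and $0\le t_*-t=o(T)$, Taylor expansion gives

$$H\le k_*+u(x-x_*)+\frac{A\varphi_{xx}}2\xi^2-\big(\varphi_t+o(1)\big)\frac{N(t_*-t)}T+o(A), \tag{C1}$$

with derivatives taken at $(\bar x,\bar t)$. After passing to a further subsequence, one of two cases holds.

*Case 1: $|u|\ell\ge N^{1/6}$.* Choose $n$ odd with $n/(\ell-n)=|u|+O(1/\ell)$. Then

$$t_1=o(T),\qquad \frac{Nt_1}{AT}\sim\Big(\frac N{uL}\Big)^2 .$$

If $\varphi_x\ne0$, the coefficient of $A\tau$ in (C1) tends to $\varphi_t/\varphi_x^2>\pi^2\varphi_{xx}$. If $\varphi_x=0$, then $\varphi_t>0$ and the coefficient tends to $+\infty$. Since $\tau\le0$, in both situations $H\le\Phi+o(A)$ for some rational $v>\pi^2\kappa$. Lemma 4 gives $H(x_*,y_*,t_*)<k_*$, a contradiction.

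*Case 2: $|u|\ell<N^{1/6}$.* Now $\varphi_x=0$ and $\varphi_t>0$. With $j\ge4/\varphi_t$, the bound (C1) implies both hypotheses of Lemma 5. We reach the same contradiction.

When $\bar t=0$, the box in either case may begin at a negative time. We then start the comparison at $t=0$. This is possible because $\bar h(\bar x,0)>h_0(\bar x)$ gives $H\le k_*-cN$ across the box at that time. The claim is proved.

Thus $\bar h$ is a viscosity subsolution of (3) for $\bar t>0$. To check its initial value, fix $x_0$ and maximize

$$\bar h(x,t)-(x-x_0)^2/\delta-C_\delta t .$$

The maximum is attained at some $x_\delta=x_0+O(\sqrt\delta)$. For large $C_\delta$, the claim forces it to lie at $t=0$, with $\bar h(x_\delta,0)\le h_0(x_\delta)$. Hence $\bar h(x_0,0)\le h_0(x_\delta)$, and letting $\delta\to0$ gives $\bar h(\cdot,0)\le h_0$.

The comparison principle now yields $\bar h\le h$. Since $h$ is continuous and $|y|L^{-10}\to0$ for $|y|\le L^9$, this is the upper bound of the theorem. Exchanging atoms and vacancies gives the lower bound. ∎

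## References

1. J. Hager, *Relaxation of surface profiles by evaporation dynamics*, arXiv:cond-mat/9707192.
2. F. Lançon and J. Villain, Phys. Rev. Lett. **64**, 293 (1990).
3. H. Spohn, J. Phys. I France **3**, 69 (1993).
4. L.-H. Tang, in *Dynamics of Crystal Surfaces and Interfaces*, edited by P. M. Duxbury and T. J. Pence (Plenum, 1997). The conjecture is quoted as reported in [1].
5. A. Chame, S. Rousset, H. P. Bonzel and J. Villain, arXiv:cond-mat/9912188.
6. S. S. Manna and D. Dhar, arXiv:2611.13622.
7. T. Funaki and H. Spohn, Commun. Math. Phys. **185**, 1 (1997).
8. B. Laslier and F. L. Toninelli, Commun. Math. Phys. **358**, 1117 (2018).
9. P. Caputo, F. Martinelli and F. L. Toninelli, Commun. Math. Phys. **311**, 157 (2012).
10. A. Aggarwal and F. Toninelli, arXiv:2605.26664.
11. C. Labbé, B. Laslier, F. Toninelli and L. Zambotti, arXiv:2404.18803.
12. Y. Giga, S. Goto, H. Ishii and M.-H. Sato, Indiana Univ. Math. J. **40**, 443 (1991); M. Ohnuma and K. Sato, Commun. Partial Differ. Equ. **22**, 381 (1997).
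13. P. Juutinen, P. Lindqvist and J. J. Manfredi, SIAM J. Math. Anal. **33**, 699 (2001).
14. N. R. Smith, P. Le Doussal, S. N. Majumdar and G. Schehr, arXiv:2106.05014.
15. B. Simon, *Orthogonal Polynomials on the Unit Circle*, Part 1 (AMS, 2005), Chap. 6.
16. I. M. Gessel, J. Combin. Theory A **53**, 257 (1990).
17. J. D. Vaaler, Bull. Amer. Math. Soc. **12**, 183 (1985).
18. T. J. Lyons and W. Zheng, Astérisque **157–158**, 249 (1988).
19. M. Luby, D. Randall and A. Sinclair, SIAM J. Comput. **31**, 167 (2001); D. B. Wilson, Ann. Appl. Probab. **14**, 274 (2004).
20. T. E. Harris, Ann. Probab. **5**, 451 (1977).
21. G. Barles and P. E. Souganidis, Asymptotic Anal. **4**, 271 (1991).
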